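\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\def\R{{\mathbb R}}
\newcommand{\bM}{\mathbf M}
\newcommand{\bS}{\mathbf S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\cT}{\mathcal T}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}
\newcommand{\supp}{\operatorname{supp}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}{Conjecture}
\numberwithin{equation}{section}

\title[Hypersurfaces with slow Fourier decay]{Sharp maximal estimates for hypersurfaces with slow Fourier decay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the maximal average over dilates of a smooth finite type hypersurface in $\R^d$ carrying a measure with Fourier decay of order $q<1/2$. Iosevich and Sawyer conjectured that it is bounded on $L^p$ for $p>1/q$. We prove this for $q\le 1/d$ in every dimension, and for all $q$ in $\R^4$ on the set where the density is positive. In the remaining cases we reach the conjectured exponent up to an additive error smaller than $1/4$.
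\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge3$, and let $S\subset\R^d$ be parametrized by $\Gamma(u)=(u,\gamma(u))$ with $\gamma\in C^\infty(\R^{d-1})$. Given a nonnegative $\psi\in C_0^\infty(\R^{d-1})$, put
\[
\langle\sigma,f\rangle=\int f(\Gamma(u))\psi(u)\,du,\qquad
\mathcal Mf(x)=\sup_{t>0}\Big|\int f(x-ty)\,d\sigma(y)\Big|.
\]
We say that $\gamma$ has type at most $k$ if at each point of $\supp\psi$ some $\partial^\alpha\gamma$ with $2\le|\alpha|\le k$ is nonzero, and that it has finite type if this holds for some $k$.

The $L^p$ theory of $\mathcal M$ begins with the theorems of Stein \cite{S} and Bourgain \cite{B} on spheres and circles. For general surfaces, a basic question is what can be deduced from
\begin{equation}\label{decay}
|\hat\sigma(\xi)|\le C|\xi|^{-q}.
\end{equation}
If $q>1/2$, then $L^2$ methods give boundedness for $p>1+1/(2q)$ (\cite{G,R}). For slower decay the expected answer is due to Stein ($q=1/2$) and to Iosevich and Sawyer \cite{IS2} ($q<1/2$).

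\begin{conj}\label{conj}
If \eqref{decay} holds with $0<q\le1/2$, then $\mathcal M$ is bounded on $L^p$ whenever $p>1/q$.
\end{conj}

S.~Oh \cite{Oh} settled the case $q=1/2$ for finite type $\gamma$. For $q<1/2$ he obtained boundedness above an exponent that grows linearly with the type $k$, and $k$ can be as large as $(d-1)/q$ even where $\psi>0$; see also \cite{SS,IU}. The conjectured range for $q<1/2$ is known for plane curves \cite{I}, for surfaces in $\R^3$ \cite{IKM}, and for classes of convex hypersurfaces \cite{IS2,IU}. There are also results under conditions on the Newton polyhedron \cite{Gb}. In $\R^4$, Ikromov and Toshpulatov \cite{IT} recently treated polynomial graphs whose Gaussian curvature vanishes identically.

Our main result requires no structural assumption on $\gamma$.

\begin{thm}\label{thm:main}
Let $\gamma$ have type at most $k$, and let \eqref{decay} hold with $0<q\le1/2$. Suppose that
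\[
\text{\rm(a)}\quad q\le 1/d\qquad\text{or}\qquad\text{\rm(b)}\quad (d-3)kq\le d-1 .
\]
Then $\mathcal M$ is bounded on $L^p$ for $p>1/q$.
\end{thm}

The example $\gamma=1+u_1^k$ shows that $1/q$ cannot be lowered. Since \eqref{decay} always holds with $q=1/k$, case (b) contains the range $p>k$, which is stated in the preprint \cite{M}. It also gives the conjecture in $\R^4$, in the local form in which it is commonly posed (see \cite{IKM,Gb}).

\begin{thm}\label{thm:R4}
Let $d=4$, let $\gamma$ be smooth, and let \eqref{decay} hold with $0<q\le1/2$. Then the maximal operator defined by any smooth cutoff compactly supported in $\{\psi>0\}$ is bounded on $L^p$ for $p>1/q$.
\end{thm}

We do not prove Conjecture \ref{conj} in the other cases. There we lose an amount that is independent of both the dimension and the type.

\begin{thm}\label{thm:quarter}
Let $\gamma$ have finite type, and let \eqref{decay} hold with $0<q\le 1/2$. Then $\mathcal M$ is bounded on $L^p$ for
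\[
p>p(q):=\frac1q+\frac{1-2q}{4(1-q)} .
\]
\end{thm}

Note that $p(1/2)=2$ and $p(q)<1/q+1/4$. We use \eqref{decay} only through its standard consequence
\begin{equation}\label{slab}
\sigma\{y:|\xi\cdot y-\xi_0|\le T\}\le CT^q\qquad(|\xi|=1,\ \xi_0\in\R,\ T>0),
\end{equation}
which holds because the left side is at most $CT\int_{|r|\le1/T}|\hat\sigma(r\xi)|\,dr$. The three theorems remain true with \eqref{slab} as the hypothesis.

This explains how Theorem \ref{thm:R4} follows from case (b). Condition \eqref{slab} passes to the new cutoff. Moreover, if $\psi(u_0)>0$ and all derivatives of $\gamma$ of orders $2,\dots,k-1$ vanish at $u_0$, then \eqref{slab} for the tangent plane gives $r^{d-1}\le Cr^{kq}$ for small $r$. So the type on $\{\psi>0\}$ is at most $(d-1)/q$.

Case (a) follows from a description of the critical exponent above $d$. It needs no transversality assumption; see \cite{BLMW} for the role of transversality.

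\begin{thm}\label{thm:char}
Let $\gamma$ have finite type and let $p\ge d$. If
\begin{equation}\label{nec}
\sigma\{y:|\xi\cdot y-1|\le T\}\le CT^{1/p}\qquad(\xi\in\R^d,\ T>0),
\end{equation}
then $\mathcal M$ is bounded on $L^{\tilde p}$ for all $\tilde p>p$. Conversely, boundedness on $L^p$ implies \eqref{nec}.
\end{thm}

Indeed, \eqref{slab} implies \eqref{nec} with $p=1/q$, as $\sigma$ has compact support. The converse part is the example of \cite{IS1}. If $f$ is the indicator of $\{|\xi\cdot x|\le2T,\ |x|\le2R\}$ with $R$ large, then the choice $t=\xi\cdot x$ shows that $\mathcal Mf$ dominates the left side of \eqref{nec} on $\{1\le\xi\cdot x\le2,\ |x|\le R\}$.

To prove the theorems we cut $S$ into a few pieces, each of which becomes a union of nondegenerate curves once its convex hull is normalized. The pieces come from repeated use of the Yomdin--Gromov parametrization. For $p\ge d$, a piece of mass $v$ whose hull has width $\theta$ contributes about $v\theta^{-1/p}$, and this is exactly what \eqref{slab} controls. For $p<d$ we interpolate with an $L^2$ estimate. Here we sort points by the size of the derivatives of $\gamma$, as in \cite{Oh}, and use the fact that a thin piece of a graph can be thickened inside a slab.

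The estimate for curves is a uniform version of the helical maximal theorem. That theorem is due to \cite{KLO,BGHS} for $d=3$, to \cite{GMO} for $d=4$, and to Gan, C.~Oh and Shin \cite{GOS} in general. We need uniformity over translates and over slightly degenerating curves, so we give a proof. It shares with \cite{GOS} the weighted formulation of \cite{KLO}, a frequency decomposition of the kind used in \cite{GMO}, and refined decoupling \cite{GIOW}, which we use in a weighted form similar to that of \cite{CIW}. A short absorption argument takes the place of the weighted Kakeya-type estimate of \cite{GOS}.

\subsection*{Organization of the paper}
Section \ref{sec:red} reduces the theorems to Proposition \ref{prop:main}. Sections \ref{sec:curves} and \ref{sec:thick} prove this proposition, taking the estimate for curves (Theorem \ref{thm:curve}) for granted. Section \ref{sec:dec} proves that estimate.

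\section{Reduction to a single scale}\label{sec:red}

Let $\gamma$ have type at most $k$. Fix a small $\epsilon>0$ and put $L=10kd^2$. The scale $\delta>0$ may be assumed small in terms of all other parameters.

\subsection*{Notation}
The constants in $\lesssim$, $\sim$ and $O(\cdot)$ may depend on $\gamma,\psi,p,q,\epsilon$, but not on $\delta$. We write $A\la B$ if $A\lesssim\delta^{-C\epsilon}B$ with $C$ depending only on $d,k,p,q$, and $A\approx B$ if $A\la B\la A$. Polynomials have degree $O(1)$, and semialgebraic sets and maps have complexity $O(1)$. These may depend on $\epsilon$, so they never enter the exponent $C$. We freely use the equivalence of norms on spaces of polynomials, and van der Corput's bound
\begin{equation}\label{vdc}
|\{x\in\R:|P(x)|\le T,\ |P^{(j)}(x)|\ge H\}|\lesssim(T/H)^{1/j}
\end{equation}
for polynomials $P$. Until Section \ref{sec:dec}, $\phi$ denotes a function $\phi(y)=\xi\cdot y-\xi_0$ with $|\xi|=1$.

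\medskip

Fix $\varphi\sim(1+|x|)^{-d-1}$ with $\int\varphi=1$ and $\supp\hat\varphi\subset B(0,1)$, and set $\varphi_\delta=\delta^{-d}\varphi(\cdot/\delta)$. For a positive measure $\mu$ supported in $B(0,O(1))$, let $\bM_p(\mu)$ be the norm on $L^p$ of
\[
f\mapsto\sup_{1\le t\le2}\Big|\int f*\varphi_\delta(x-ty)\,d\mu(y)\Big| .
\]
This quantity is monotone and subadditive in $\mu$, and log-convex in $1/p$. It changes by a bounded factor if the mass of $\mu$ is moved by $O(\delta)$. Discretizing $t$ gives
\begin{equation}\label{triv}
\bM_p(\mu)\lesssim\delta^{-1/p}\|\mu\|,\qquad1\le p\le\infty .
\end{equation}

\begin{lem}\label{lem:eps}
Let $p_0\ge2$. If $\bM_{p_0}(\sigma)\la1$ for every small $\epsilon$, then $\mathcal M$ is bounded on $L^p$ for $p>p_0$.
\end{lem}

\begin{proof}
Let $\sigma_t$ be the dilate of $\sigma$, and take $p_1>\max\{p,4k-4,6\}$. By \cite[Theorem 1.3]{Oh} and a partition of unity, $f\mapsto f*\sigma_t$ maps $L^{p_1}(\R^d)$ to $L^{p_1}_{\mathfrak b}(\R^{d+1})$, locally in $t\in(1/2,4)$, for every $\mathfrak b<2/p_1$. Let $P_\lambda$ be a Littlewood--Paley projection. By Sobolev embedding, $\sup_{1\le t\le2}|P_\lambda f*\sigma_t|$ has operator norm $O(\lambda^{-1/(2p_1)})$ on $L^{p_1}$. Since $|P_\lambda f|\lesssim|f|*\varphi_{1/\lambda}$, its norm on $L^{p_0}$ is $O(\lambda^{C\epsilon})$. Hence its norm on $L^p$ is $O(\lambda^{-c})$ for some $c>0$.

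Rescaling and the inequality $\sum_j\|P_{2^j}f\|_p^p\lesssim\|f\|_p^p$ extend this bound to $\sup_j\sup_{2^j\le t\le2^{j+1}}|P_{2^{-j}\lambda}f*\sigma_t|$. We sum over dyadic $\lambda\ge1$ and bound the low frequencies by the Hardy--Littlewood maximal function.
\end{proof}

All theorems of the introduction are therefore consequences of the following.

\begin{prop}\label{prop:main}
We have $\bM_p(\sigma)\la1$ in each of the following cases:
\begin{enumerate}
\item[(i)] \eqref{nec} holds and $p\ge d$;
\item[(ii)] \eqref{slab} holds, $q\le1/2$, and $p=p(q)$;
\item[(iii)] \eqref{slab} holds, $1/d\le q\le1/2$, $(d-3)kq\le d-1$, and $p=1/q$.
\end{enumerate}
\end{prop}

We first pass to polynomials. Cover $\supp\psi$ by $\la1$ cubes $Q$ of side $\delta^\epsilon$. On $3Q$, Taylor's theorem gives polynomials $\gamma_Q,\psi_Q$ with bounded coefficients such that $\|\gamma-\gamma_Q\|_{C^k}\le\delta^L$ and $\psi\le\psi_Q\le\psi+\delta^L$. Let $\sigma_Q$ be the measure defined by $\gamma_Q$ and $\psi_Q1_Q$. It suffices to prove $\bM_p(\sigma_Q)\la1$.

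For cases (ii) and (iii) we compare $\bM_p$ with
\[
\bS_p(\mu)=\sup_{\phi,\ T\ge\delta}T^{-1/p}\mu\{|\phi|\le T\}.
\]

\begin{prop}\label{prop:MS}
Let $\mu$ be the image of Lebesgue measure on $[-1,1]^m$, $m\le2d$, under a bounded polynomial map into $\R^d$. Then $\bM_p(\mu)\la\bS_p(\mu)$ for $p=2$ and $p=d$.
\end{prop}

The case $p=d$ is proved in Section \ref{sec:curves}.

\subsection{Proof of Proposition \ref{prop:MS} for $p=2$}
The main theorem of \cite{BGZZ} states that
\[
\Big|\int_{[0,1]^m}e^{iP}\Big|\lesssim\sup_{a\in\R}|\{y\in[0,1]^m:a\le P(y)\le a+1\}|
\]
for bounded semialgebraic $P$, with a constant depending only on $m$ and the complexity. Hence $|\hat\mu(\xi)|^2\lesssim(\delta+|\xi|^{-1})\bS_2(\mu)^2$.

Choose a Schwartz function $\chi$ with $\supp\hat\chi\subset[-1,1]$, $\chi(0)=0$ and $|\chi|\ge1$ on $[1,2]$. Let $1\le\lambda\lesssim1/\delta$. As a function of $t$, $\chi(t)P_\lambda f*\mu_t(x)$ has frequencies $O(\lambda)$. By Bernstein's inequality and Plancherel's theorem,
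\[
\Big\|\sup_{1\le t\le2}|P_\lambda f*\mu_t|\Big\|_2^2
\lesssim\lambda\sup_{|\xi|\sim\lambda}\int|\chi(t)\hat\mu(t\xi)|^2dt\,\|f\|_2^2
\lesssim\bS_2(\mu)^2\|f\|_2^2 .
\]
There are $O(\log(1/\delta))$ dyadic $\lambda$, and the frequencies below $1$ contribute $O(\|\mu\|)=O(\bS_2(\mu))$. \qed

\section{Decomposition into nondegenerate curves}\label{sec:curves}

The goal of this section is to deduce Proposition \ref{prop:main}(i) and the rest of Proposition \ref{prop:MS} from the following estimate.

\begin{thm}\label{thm:curve}
Let $c:[0,1]\to\R^d$ be a polynomial curve with $|c|\lesssim1$ and $|\det(c',\dots,c^{(d)})|\ga1$. Let $a\in\R^d$ and $A\in GL_d(\R)$ satisfy $|a|,\|A\|\lesssim1$, and let $\mu$ be the image of Lebesgue measure under $a+Ac$. Then
\[
\bM_p(\mu)\la(1+|A^{-1}a|)^{1/p},\qquad p\ge d.
\]
\end{thm}

\subsection{Construction of charts}
Let $m\le2d$, and consider maps $\tau$ from a cube in $\R^m$ to $\R^m$. A \emph{differential polynomial} $\cQ(\tau)$ is a polynomial with bounded coefficients in $\tau$ and its derivatives of order at most $d$, such that $\cQ(\tau(h\,\cdot))=h^e\cQ(\tau)(h\,\cdot)$ for some $0\le e\le d^2$. Put
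\[
\cQ^*(\tau,y)=\sup_\omega\big|\cQ\big(\tau(y+\omega(\cdot))\big)(0)\big|,\qquad
\cQ^*(\tau)=\sup_y\cQ^*(\tau,y),
\]
where $\omega:\R^m\to\R^m$ runs over polynomial maps of degree at most $d$ with $\omega(0)=0$ and coefficients in $[-1,1]$.

The expression inside the absolute value is a polynomial in the coefficients of $\omega$. If $P_\cQ(y)$ is its coefficient vector, then $|P_\cQ(y)|\sim\cQ^*(\tau,y)$. By the chain rule,
\begin{equation}\label{cov}
\cQ^*(\tau\circ\tau',y)\lesssim\cQ^*(\tau,\tau'(y))\qquad\text{if }\|\tau'\|_{C^d}\lesssim1 .
\end{equation}

We use the Yomdin--Gromov lemma (\cite{Y,Gr}; see \cite{PW} for a complete proof). It says that, for each $r$, a semialgebraic subset of $[0,1]^m$ is, up to a null set, the union of the images of $O_r(1)$ semialgebraic maps on $(0,1)^m$ of complexity $O_r(1)$ and $C^r$ norm at most $1$.

\begin{lem}\label{lem:chart}
Let $U\subset B(0,O(1))\subset\R^m$ be semialgebraic, and let $\psi$ be a polynomial with bounded coefficients that is nonnegative on $U$. Fix a list of $O(1)$ differential polynomials. Then there are $\la1$ maps $\tilde\pi:[-2,2]^m\to U$, each within $\delta^L$ in $C^d$ of a bounded polynomial map $\pi$, and numbers $v=v_\pi\ge\delta$, such that
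\begin{enumerate}
\item[(a)] $\psi1_U\,du\la\sum v\,\tilde\pi_*(dy|_{[-1,1]^m})$, apart from a measure of mass $\la\delta$;
\item[(b)] $v\,\tilde\pi_*(dy|_{[-2,2]^m})\la\psi1_U\,du$;
\item[(c)] $\cQ^*(\pi)\la\inf|\cQ(\pi)|+\delta^L$ on $[-2,2]^m$, for each $\cQ$ in the list.
\end{enumerate}
\end{lem}

\begin{proof}
Add $\cQ_0(\tau)=\psi(\tau)\det D\tau$ to the list. Let $K=\delta^{-\epsilon}$ and fix an integer $r\ge d+L/\epsilon$. By a chart we mean a semialgebraic map $\tau:(0,1)^m\to U$ with $\|\tau\|_{C^r}\lesssim1$. We start with $O(1)$ charts covering almost all of $U$, and treat each chart as follows.

If $\cQ_0^*(\tau)\le\delta$, we discard $\tau$; its image has mass at most $\delta$. Otherwise call $\cQ$ active if $\cQ^*(\tau)\ge\delta^L$. Call $y$ bad if it is within $K^{-1}$ of the boundary, or if $\cQ^*(\tau,y)\le K^{-1}\cQ^*(\tau)$ for some active $\cQ$. Parametrize the $2m$ boundary layers affinely and each of the other bad sets by the Yomdin--Gromov lemma. Composing with $\tau$ gives $O(1)$ new charts.

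By \eqref{cov}, passing to a new chart multiplies every $\cQ^*$ by $O(1)$, and some active one by $O(K^{-1})$. For a boundary layer this is $\cQ_0^*$. So $\prod_\cQ(\cQ^*+\delta^{L+1})$ drops by a factor $K^{1/2}$ at least. The procedure therefore stops after $O(1)$ generations, and all complexities and $C^r$ norms remain $O(1)$.

It remains to cover the good points of a chart $\tau$. For active $\cQ$, interpolation between $C^0$ and $C^{r-d}$ gives
\[
\|\nabla P_\cQ\|_\infty\lesssim\|P_\cQ\|_\infty^{1-1/(r-d)}\lesssim K\cQ^*(\tau).
\]
Let $y$ be good. Any $O(1)$ polynomials are simultaneously comparable to their norms at some point of a given ball. So there is an $\omega$ in a fixed small neighborhood of the identity map such that $|\cQ(\tau(y+\omega(\cdot)))|\gtrsim K^{-1}\cQ^*(\tau)$ at the origin, for all active $\cQ$. By the gradient bound this persists within distance $O(K^{-3})$ of the origin. Define
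\[
\tilde\pi(z)=\tau\big(y+\omega(K^{-3}z)\big),\qquad v=\cQ_0^*(\tau).
\]
Homogeneity and \eqref{cov} give (c) for $\tilde\pi$, and also $|\cQ_0(\tilde\pi)|\approx v$. The good set is covered by $O(K^{3m})$ sets $y+\omega(K^{-3}[-1,1]^m)$. The fibers of $\tilde\pi$ are discrete and semialgebraic, so they have $O(1)$ points. Thus (a) and (b) follow from the area formula. Finally, the derivatives of $\tilde\pi$ of order $r$ are $O(K^{-3r})$, so we may take $\pi$ to be its Taylor polynomial of degree $r-1$.
\end{proof}

For $\Sigma:[-2,2]^m\to\R^j$ with $j\le d$, let $\cW(\Sigma)=\det(\partial_1\Sigma,\dots,\partial_1^j\Sigma)$, and define $\cW^*$ as above.

\begin{lem}\label{lem:hull}
If $\Sigma$ is a polynomial map, then $\cW^*(\Sigma)$ is comparable to the volume of the convex hull of its image.
\end{lem}

\begin{proof}
Both quantities vanish if the image lies in a hyperplane, and both are multiplied by the Jacobian under affine maps. By John's theorem we may therefore assume that the hull lies between $B(0,1)$ and $B(0,j)$. Such maps $\Sigma$ form a compact set on which $\cW^*$ is continuous, so it is enough to see that $\cW^*(\Sigma)\neq0$.

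Take a polynomial curve through $j+1$ interior points of the cube whose images are affinely independent. The derivative of its composition with $\Sigma$ has linearly independent polynomial components. Their Wronskian thus has finitely many zeros, and is nonzero at some point where the curve is inside the cube.
\end{proof}

\subsection{Proofs of Proposition \ref{prop:MS} for $p=d$ and Proposition \ref{prop:main}(i)}
In both cases the measure has the form $\mu=\Phi_*(\psi1_U\,du)$ with $\Phi,\psi$ polynomial and $U$ a cube. Apply Lemma \ref{lem:chart} with $\cQ(\tau)=\cW(\Phi\circ\tau)$, and put $\Sigma=\Phi\circ\pi$. By (a) and \eqref{triv},
\[
\bM_p(\mu)\la1+\max_\pi v\,\bM_p(\Sigma_*dy).
\]
Let $a+AB(0,1)$ be the John ellipsoid of the hull of $\Sigma$, and let $\theta$ be its shortest semiaxis. Suppose that $\theta\ge\delta^{L/(2d)}$, and write $\Sigma=a+A\Sigma_0$. Then $|\Sigma_0|\lesssim1$, while (c) and Lemma \ref{lem:hull} give $|\cW(\Sigma_0)|\ga1$. Theorem \ref{thm:curve} applies to every curve $\Sigma(\cdot,y_2,\dots,y_m)$, and Minkowski's inequality yields
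\begin{equation}\label{piece}
\bM_p(\Sigma_*dy)\la(1+|A^{-1}a|)^{1/p},\qquad p\ge d.
\end{equation}

In the setting of Proposition \ref{prop:MS}, (b) gives $v\la(\theta+\delta)^{1/d}\bS_d(\mu)$. We use \eqref{piece} and $|A^{-1}a|\lesssim1/\theta$ if $\theta\ge\delta$, and \eqref{triv} otherwise. Since $\bS_d(\mu)\gtrsim1$, the proposition follows.

Now let $\mu=\sigma_Q$. The type condition implies \eqref{slab} with exponent $1/k$. So (b) gives $\delta\le v\la(\theta+\delta^L)^{1/k}$. Hence $\theta\ga\delta^k$, and \eqref{piece} is available. Let $b=A^{-1}a$. If $|b|\le1$ we are done, as $v\la1$. Otherwise put $\xi=(A^\intercal)^{-1}b/|b|^2$. Then $|\xi\cdot y-1|\lesssim1/|b|$ on the $\theta$-neighborhood of the hull. By (b) and \eqref{nec}, $v\la|b|^{-1/p}+\delta^L$, and the last term can be dropped because $v\ge\delta$. This proves Proposition \ref{prop:main}(i). \qed

\section{Thickening the pieces}\label{sec:thick}

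We turn to cases (ii) and (iii) of Proposition \ref{prop:main}. Fix $Q$, put $n=d-1$, and write $\gamma,\psi$ for $\gamma_Q,\psi_Q$. We regard $\phi$ as the function $\phi\circ\Gamma$ of $u$, and $\nabla$ always means the gradient in $u$. By \eqref{slab},
\begin{equation}\label{slabQ}
\int_{\{u\in3Q:|\phi|\le T\}}\psi\,du\lesssim(T+\delta^L)^q .
\end{equation}
For each $\phi$, either $|\xi_d|\gtrsim1$ or $|\nabla\phi|\sim1$ everywhere.

\subsection{The pieces and their properties}
Let $D_j(u)=\max_{|\alpha|=j}|\partial^\alpha\gamma(u)|$. Let $w(u)$ be the largest $w\le\delta^\epsilon$ such that
\[
D_j(u)w^j\le\delta+D_2(u)w^2\qquad\text{for all }j\ge3,
\]
and put $h(u)=\delta+D_2(u)w(u)^2$. Then $w(u)\gtrsim\delta^{1/3}$, and $w(u)^k\lesssim h(u)\lesssim w(u)^2$ by the type condition. By Taylor's formula, $w(\cdot)$ and $h(\cdot)$ vary by bounded factors on $B(u,c_0w(u))$ for a small constant $c_0$.

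Split $Q$ into $\la1$ semialgebraic sets $U$ with the following properties. First, $w\le w(u)<2w$ and $h(u)\sim w^\kappa$ on $U$, for fixed numbers $w$ and $\kappa\in[2,k]$. Second, either $w(u)=\delta^\epsilon$ on $U$, or $|\partial^\alpha\gamma(u)|w(u)^{|\alpha|}=h(u)$ on $U$ for a fixed $\alpha$ with $|\alpha|\ge3$.

In the latter case write $\partial^\alpha=\partial_i\partial^\beta$. Then $|\partial^\beta\gamma|\lesssim w^{\kappa-|\beta|}$ and $|\partial_i\partial^\beta\gamma|\sim w^{\kappa-|\beta|-1}$ on $U$. So in both cases there is an $i$ such that
\begin{equation}\label{thin}
U\text{ meets each line in the $u_i$ direction in $O(1)$ intervals of length }O(w).
\end{equation}
Also $D_j\lesssim\min\{1,w^{\kappa-j}\}$ on $U$, whence
\begin{equation}\label{growth}
D_jr^j\lesssim r^\kappa\qquad(j\ge2,\ w\le r\le1).
\end{equation}

Apply Lemma \ref{lem:chart} to each $U$, with a list to be specified below. For a small constant $c_1$, let $\mu_\pi$ be the image of $v\,dy\,dz$ on $[-1,1]^{2n}$ under
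\[
(y,z)\mapsto\Gamma(\pi(y)+c_1wz).
\]
A nonnegative polynomial on a box is bounded by a constant times its average. Hence for $u'\in Q$,
\[
\psi(u')\lesssim\int_{\{u\in Q:|u-u'|_\infty\le c_1w(u)/2\}}w(u)^{-n}\psi(u)\,du .
\]
Together with (a) this gives $\bM_p(\sigma_Q)\la1+\max_\pi\bM_p(\mu_\pi)$.

From now on we fix $\pi$ and put $\Sigma=\Gamma\circ\pi$. We view $\phi$, $\nabla\phi$ and $\nabla\gamma$ as functions of $y$ through $u=\pi(y)$.

\begin{lem}\label{lem:thick}
Suppose that $|\phi|\le T$ and $|\nabla\phi|\le g$ on $G\subset[-2,2]^n$. Then $v|G|\la(T+\delta^L)^q$, and
\[
v|G|\la\frac wr\,(T+gr+r^\kappa)^q\qquad\text{for }w\le r\le1 .
\]
In particular, $v\la w$.
\end{lem}

\begin{proof}
By (b), the set $G'=\tilde\pi(G)\subset U$ has $\psi\,du$-measure $\ga v|G|$. So the first claim follows from \eqref{slabQ}.

For the second we may assume $r\le\delta^\epsilon$. On each line in \eqref{thin}, cover $G'$ by $O(1)$ intervals $J$ of length $w$ that meet $G'$. Let $J'\supset J$ have length $r$. Then
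\[
\int_{J'}\psi\gtrsim r\sup_{J'}\psi\ge\frac rw\int_J\psi .
\]
Thus the $r$-neighborhood of $G'$ has measure $\ga(r/w)v|G|$. On it $|\phi|\lesssim T+gr+r^\kappa$ by \eqref{growth}, and we apply \eqref{slabQ}. The last claim is the case $r=1$.
\end{proof}

Define
\[
V(\phi,T)=v\,|\{y\in[-1,1]^n:|\phi|+w|\nabla\phi|\le T\}|,\qquad
\mathbf V_p=\sup_{\phi,\ T\ge w^\kappa}T^{-1/p}V(\phi,T).
\]

\begin{lem}\label{lem:V}
We have $\bM_p(\mu_\pi)\la\mathbf V_p$ for $p=2$ and $p=d$.
\end{lem}

\begin{proof}
Fix $\phi$ and $T_0\ge\delta$, and let $T(y)=|\phi|+w|\nabla\phi|+w^\kappa$. All coefficients of the polynomial $z\mapsto\phi(\pi(y)+wz)$ are $O(T(y))$. Suppose that $T(y)$ exceeds a large multiple of $T_0$. Then some coefficient of order at most $2$ is $\gtrsim T(y)$ in absolute value. This follows from the definition of $h$ if $|\xi_d|\gtrsim1$, and from $|\nabla\phi|\sim1$ otherwise.

As $c_1$ is small, some directional derivative of order at most $2$ is then $\gtrsim T(y)$ throughout $|z|_\infty\le c_1$. By \eqref{vdc},
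\[
\mu_\pi\{|\phi|\le T_0\}\lesssim v\int_{[-1,1]^n}\min\{1,T_0/T(y)\}^{1/2}dy\le v\int_{[-1,1]^n}(T_0/T(y))^{1/p}dy .
\]
A dyadic decomposition in $T(y)$ gives $\bS_p(\mu_\pi)\la\mathbf V_p$. Now apply Proposition \ref{prop:MS} to $\mu_\pi/v$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:main}(ii)}
The list consists of the components of $\partial_1(\nabla\gamma\circ\tau)$. By Lemma \ref{lem:V} and interpolation with $L^\infty$, it suffices to show that $V=V(\phi,wg)$ satisfies
\begin{equation}\label{goal2}
V^2v^{p-2}\la wg\qquad\text{for }g\ge w^{\kappa-1}.
\end{equation}
Since $V\lesssim v\la w$, this is clear if $\kappa\le p$ or $g\ge1$. Assume that neither holds, and put $b=1/\kappa$ and $a=q-b>0$.

Let $\rho=w^{\kappa-1}+\sup|D(\nabla\gamma\circ\pi)|$. We claim that
\begin{equation}\label{three}
v\la w\rho^a,\qquad V\la vg/\rho,\qquad V\la wg^{a/(1-b)} .
\end{equation}
The function defining the tangent plane at $\pi(0)$ is $O(\rho)$ on the whole cube, and so is its gradient. Lemma \ref{lem:thick} with $r=\min\{1,\rho^b\}$ gives the first bound. The second is trivial if $\rho\lesssim w^{\kappa-1}$ or $|\nabla\phi|\sim1$. Otherwise (c) shows that one component of $\partial_{y_1}\nabla\phi$ is $\ga\rho$ in absolute value everywhere, and we use \eqref{vdc}. The third is Lemma \ref{lem:thick} with $r^{\kappa-1}=g$.

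The first two bounds give $V\la wg(v/w)^{1-1/a}$. Raise this to the power $\beta=(p-2)a/(1-a)$, which lies in $[0,2]$, and raise the third bound to the power $2-\beta$. We get
\[
V^2v^{p-2}/(wg)\la w^{p-1}g^{\beta-1+(2-\beta)a/(1-b)} .
\]
The right side is monotone in $g$, and is at most $1$ when $g=1$. When $g=w^{\kappa-1}$ it equals $w^{\kappa\mathcal E}$, where
\[
\mathcal E=2q-1+(p-2)\Big(q-\frac{a(q-a)}{1-a}\Big).
\]
We have $a(q-a)/(1-a)\le q^2/(4-3q)$, because the quadratic $(4-3q)a^2-(4q-2q^2)a+q^2$ has negative discriminant. Since
\[
p-2=\frac{(1-2q)(4-3q)}{4q(1-q)},\qquad q-\frac{q^2}{4-3q}=\frac{4q(1-q)}{4-3q},
\]
it follows that $\mathcal E\ge0$. This proves \eqref{goal2}. \qed

\subsection{Proof of Proposition \ref{prop:main}(iii)}
Write $\partial=\partial_{y_1}$ and $\cW=\cW(\Sigma)$. Where $\cW\ne0$, define functions $a_{ij}$ and vector fields $Y_i$ by
\begin{equation}\label{aij}
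\partial_{y_i}\Sigma=\sum_{j=1}^da_{ij}\partial^j\Sigma,\qquad Y_i=\partial_{y_i}-a_{i1}\partial\qquad(2\le i\le n).
\end{equation}
The list consists of $\cW$, the Wronskians of the projections of $\Sigma$ to the coordinate hyperplanes, the products $\cW a_{ij}$, and the components of $\partial\nabla\gamma$ and $\cW\,Y_i\nabla\gamma$. By Cramer's rule these are differential polynomials in $\pi$.

Let $\mathcal H$ be the hull of $\Sigma$ and $\theta$ its width. Lemma \ref{lem:thick} gives $\delta\le v\la(\theta+\delta^L)^q$. So $\theta\ga\delta^d$ and $|\mathcal H|\ga\delta^{d^2}$. By (c) and Lemma \ref{lem:hull}, $|\cW|\approx|\mathcal H|$ everywhere. Consequently,
\begin{equation}\label{const}
\sup|F|\la\inf|F|+\delta^{L/2}
\end{equation}
if $F$ is one of the $a_{ij}$, or a component of $\partial\nabla\gamma$ or $Y_i\nabla\gamma$.

Put $\alpha_{ij}=\sup|a_{ij}|$ and $E=\sup|\phi|\gtrsim\theta$. Normalizing $\mathcal H$ by an affine map, which does not change $a_{ij}$, we see that at every point
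\begin{equation}\label{nondeg}
|\partial^la_{ij}|\la\alpha_{ij}\la1,\qquad
|\partial^l\phi|\lesssim E\la\max_{0\le j\le d}|\partial^j\phi|\qquad(0\le l\le2d).
\end{equation}
The piece behaves like a curve down to the scale
\[
s=\max_{i,j\ge2}\alpha_{ij}^{1/j}\la1 .
\]
Since $|\partial_{y_1}\Sigma\wedge\partial_{y_2}\Sigma|\la s^2$, we have $|\det D\pi|\la s^2$. So (b) gives $s\ga\delta^{1/2}$. We will prove
\begin{equation}\label{goal3}
\mathbf V_p\la(vs)^{1-1/(pq)}\qquad\text{for }p=2\text{ and }p=d.
\end{equation}
By Lemma \ref{lem:V} and interpolation, this implies $\bM_{1/q}(\mu_\pi)\la1$.

Let $X=s\partial$, $\phi_l=X^l\phi$ and $\Lambda=\max_{0\le l\le d}|\phi_l|$. By \eqref{nondeg}, $\Lambda\ga s^dE$, and $|\phi_l|\la\Lambda$ for $l\le2d$. Differentiating \eqref{aij} gives
\begin{equation}\label{Yphi}
Y_i\phi_l=\sum_{\substack{1\le j\le d,\ 0\le m\le l\\(j,m)\ne(1,0)}}\binom lm(\partial^ma_{ij})\,s^{m-j}\phi_{j+l-m}.
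\end{equation}
All coefficients here are $\la1$. Therefore
\begin{equation}\label{gron}
|X\phi_l|+|Y_i\phi_l|\la\Lambda\qquad(0\le l\le d).
\end{equation}

Let $\varrho$ be the largest of $\sup|X\nabla\gamma|$ and the numbers $\sup|Y_i\nabla\gamma|$. Start from $y\in[-1,1]^n$ and flow along $Y_2,\dots,Y_n,X$ in turn, for times at most $\delta^{C\epsilon}$ with $C$ large. This sweeps out a subset of $[-2,2]^n$ of measure $\ga s$. On it $|\phi|\lesssim\Lambda(y)$ by \eqref{gron} and Gronwall's inequality, and $|\nabla\phi|\lesssim|\nabla\phi(y)|+\varrho$. Lemma \ref{lem:thick} and the bound $vs\ga\delta^2$ now give
\begin{align}
vs&\la\Lambda(y)^q,\label{box1}\\
vs&\la R^{-1}\big(\Lambda(y)+Rw(|\nabla\phi(y)|+\varrho)+(Rw)^\kappa\big)^q\qquad(1\le R\le1/w).\label{box2}
\end{align}

\subsection*{When $p=d$}
By \eqref{nondeg} and \eqref{vdc}, $\mathbf V_d\la v\theta^{-1/d}$. Some projection of $\mathcal H$ to a coordinate hyperplane has volume $\gtrsim|\mathcal H|/\theta$. So (c) and Lemma \ref{lem:hull} give $|\partial\Sigma\wedge\dots\wedge\partial^{d-1}\Sigma|\ga|\mathcal H|/\theta$. Choose $\phi$ with $\phi_0=\dots=\phi_{d-1}=0$ at $y=0$. Then $\Lambda(0)\la s^d\theta$, and \eqref{box1} yields $\theta^{-1/d}\la s(vs)^{-1/(dq)}$. This proves \eqref{goal3} for $p=d$.

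\subsection*{When $p=2$}
The right side of \eqref{goal3} is $\ga1$, so we may assume $w^\kappa\le T\le1$. Split the set defining $V(\phi,T)$ into $\la1$ sets $G$, on each of which $\Lambda\sim T_1$ for a dyadic number $T_1$. Write $|G|=s/Z$. Then \eqref{goal3} reduces to
\begin{equation}\label{goal4}
vs\la(TZ^2)^q .
\end{equation}
If $Z\le1$, Lemma \ref{lem:thick} gives $vs\la ZT^q\le(TZ^2)^q$. If $Z>1$ and $T_1\lesssim T$, we use \eqref{box1}. So assume that $Z>1$ and that $T_1$ exceeds a large multiple of $T$. We claim that
\begin{equation}\label{claim}
w\varrho\la TZ,\qquad T_1\la TZ^{d-1}.
\end{equation}

Granting this, take $R=Z^{(d-3)q}$. The hypothesis $(d-3)kq\le d-1$ gives $R^\kappa\le Z^{d-1}$, and also $RZ\le Z^{d-1}$. If $R\le1/w$, then \eqref{box2} at a point of $G$ gives
\[
vs\la R^{-1}(TZ^{d-1})^q=(TZ^2)^q .
\]
If $R>1/w$, then $d>3$ and $TZ^2\ge w^{\kappa-2/((d-3)q)}\ge w^{1/q}$. In this case \eqref{goal4} follows from $v\la w$.

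To prove \eqref{claim}, we first show that for each $i$, each polynomial $F$ and all $\eta,H>0$,
\begin{equation}\label{sub}
\big|\{y\in G:|F|\le\eta H,\ \max\{|XF|,|Y_iF|\}\ge H\}\big|\la s\eta .
\end{equation}
Where $|XF|\ge\delta^{C\epsilon}H$, this follows from \eqref{vdc}. On the rest we may assume $|\phi_m|\sim T_1$ for a fixed $1\le m\le d$. If $C$ is large, \eqref{gron} shows that the Jacobian of $(\phi_{m-1},F)$ in the variables $(y_1,y_i)$ has absolute value
\[
s^{-1}|\phi_m\,Y_iF-Y_i\phi_{m-1}\,XF|\gtrsim T_1H/s .
\]
The image lies in a rectangle of area $O(T_1\eta H)$, and the multiplicity is $O(1)$ by B\'ezout's theorem. This gives \eqref{sub}.

The first part of \eqref{claim} is trivial if $\varrho\le\delta$ or $|\nabla\phi|\sim1$. Otherwise, by \eqref{const}, we can apply \eqref{sub} to a component $F$ of $\nabla\phi$ with $H\approx\varrho$ and $\eta H=T/w$. The result is $1/Z\la T/(w\varrho)$, as required.

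For the second part let $K=\delta^{-C\epsilon}$, with $C$ large compared with the exponents implicit in the preceding estimates. Choose $i,j\ge2$ maximizing $\alpha_{ij}(K/s)^j$, and set $A=\alpha_{ij}s^{-j}$ and $l=d-j$. Then $A\ge K^{-d}$, and $\alpha_{ij'}s^{-j'}\le A/K$ for $j'>j$.

Consider \eqref{Yphi}. The term $(j,0)$ is $\ga A|\phi_d|$ in absolute value, by \eqref{const}. The terms with $j'>j$ are $\la A\Lambda/K$. All other terms involve only $\phi_1,\dots,\phi_{d-1}$. Hence at each point of $G$,
\[
\max_{1\le m<d}|\phi_m|\ge K^{-d-1}T_1\qquad\text{or}\qquad|Y_i\phi_l|\ga T_1 .
\]
By \eqref{vdc}, the points of the first kind have measure $\la s(T/T_1)^{1/(d-1)}$. For the second kind let $\eta=(T/T_1)^{1/(l+1)}$. Those with $|\phi_l|\le\eta T_1$ have measure $\la s\eta$ by \eqref{sub}. The others occur only if $l\ge1$, and by \eqref{vdc} they have measure $\lesssim s(T/(\eta T_1))^{1/l}=s\eta$. Since $l+1\le d-1$, we obtain $1/Z\la(T/T_1)^{1/(d-1)}$. This completes the proof of \eqref{claim}. \qed

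\section{Proof of Theorem \ref{thm:curve}}\label{sec:dec}

Let $\lambda\sim1/\delta$, and let $\nu$ be a measure on $\R^d\times[1,2]$ with $\nu(B(z,r))\le r^d$ for all balls. For a measurable family $m=(m_s)$ of probability measures on $\R^d$, put
\[
\cT_mf(x,t)=\int_0^1f*m_s(x-tc(s))\,ds .
\]
Let $\mathfrak C$ be the least constant such that
\[
\alpha^d\,\nu\{\cT_mf>\alpha\}\le\mathfrak C\|f\|_1
\]
for all $m$, all $\alpha>0$, and all $0\le f\le1$ with $\supp\hat f\subset B(0,\lambda)$. A tube of radius $r\le1$ and bounded length has $\nu$-measure $O(r^{d-1})$. Hence $\|\cT_mf\|_{L^1(\nu)}\lesssim\lambda\|f\|_1$. As $\cT_mf\le1$, it follows that $\mathfrak C$ is finite.

\begin{prop}\label{prop:C}
We have $\mathfrak C\la1$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:curve} assuming Proposition \ref{prop:C}]
After the change of variables $A$, the curve becomes $b+c$ with $b=A^{-1}a$. The kernel $\varphi_\delta$ becomes a probability density $\tilde\varphi$ with frequencies in $B(0,\lambda)$. Proposition \ref{prop:C}, with $m_s$ the Dirac mass at the origin, is a restricted weak type $(d,d)$ bound for $g\mapsto\cT_m(g*\tilde\varphi)$. Interpolating with the $L^1$ and $L^\infty$ bounds above, we find that this operator maps $L^p$ to $L^p(\nu)$ with norm $\la1$ for $p\ge d$.

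Linearize the supremum by a function $t(x)$. The image of Lebesgue measure under $x\mapsto(x-t(x)b,t(x))$ gives mass $O((1+|b|)r^d)$ to each ball of radius $r$. Taking for $\nu$ the appropriate multiple of this measure proves the theorem.
\end{proof}

\subsection{Frequency decomposition}
Choose an integer $N\approx1$ with $N\ge\delta^{-\epsilon}$ such that $|\xi|\le N\max_{1\le j\le d}|\xi\cdot c^{(j)}(s)|$ for all $\xi$ and $s$. Take a smooth partition of unity on $\R$ adapted to intervals of the form $\{z:|z-z_0|\le N^{-d}(1+|z_0|)\}$, and apply it to each of $\xi\cdot c'(s),\dots,\xi\cdot c^{(d)}(s)$. This writes $\cT_mf$ as a sum of $\mathcal K\la1$ terms
\[
\int_0^1f_s(x-tc(s))\,ds,\qquad
\hat f_s(\xi)=\hat f(\xi)\hat m_s(\xi)\prod_{j=1}^d\chi_j(\xi\cdot c^{(j)}(s)).
\]
Fix one term. Each factor in the product is the Fourier transform of a measure of mass $O(1)$. So for some probability measures $m_s'$,
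\begin{equation}\label{pos}
|f_s|\lesssim f*m_s'\le1 .
\end{equation}

Let $z_j$ be the center of the support of $\chi_j$. Put $A_j=1+|z_j|$, $A_0=1$, and
\[
\Lambda(\rho)=\max_{0\le j\le d}A_j\rho^j .
\]
With $\chi$ as in Section \ref{sec:red} and $J\subset[0,1]$ an interval, define
\[
F_J(x,t)=\chi(t)\int_Jf_s(x-tc(s))\,ds,\qquad F=F_{[0,1]} .
\]
For a frequency $(\xi,\tau)$ write $\phi(s)=\tau+\xi\cdot c(s)$. On the Fourier support of $F_J$ there is an $s\in J$ with
\begin{equation}\label{supp}
|\phi(s)|\le1,\qquad\phi^{(j)}(s)=z_j+O(N^{-d}A_j)\quad(1\le j\le d).
\end{equation}
In particular $|\phi^{(j)}(s)|\lesssim A_j$ for $0\le j\le d$. This weaker condition already gives $|(\xi,\tau)|\lesssim N\Lambda(1)$. If $J$ has length $\rho$ and left endpoint $s_J$, it also gives, by Taylor's formula and $\Lambda(1)\rho^d\le\Lambda(\rho)$,
\begin{equation}\label{taylor}
\rho^i\phi^{(i)}(s_J)=\sum_{j=i}^d\rho^j\phi^{(j)}(s)\frac{u^{j-i}}{(j-i)!}+O(N\rho\Lambda(\rho)),\qquad u=\frac{s_J-s}{\rho}.
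\end{equation}

Let $\rho_*$ be the largest of the numbers $1,N^{-1},N^{-2},\dots$ with $\Lambda(\rho_*)=1$. We call the $O(1)$ larger numbers in this sequence scales. A scale $\rho$ is \emph{regular of order $j$} if $\rho\le N^{-d-1}$ and $A_i\rho^i\le N^{-d}A_j\rho^j$ for all $i\ne j$. Necessarily $j\ge1$. The ratio of two of these monomials changes by a factor of at least $N$ from one scale to the next. So the number of irregular scales is bounded in terms of $d$. If $n_j$ is the number of regular scales of order $j$, then
\begin{equation}\label{count}
\rho_*\approx N^{-\sum n_j},\qquad\Lambda(1)\la N^{\sum jn_j}.
\end{equation}

Let $I$ run over the $N$-adic intervals of length $\rho_*$. By \eqref{vdc} applied to $\phi'$, a given $\xi$ lies in $\supp\hat f_s$ for a set of $s$ of measure $O(\rho_1)$, where
\[
\rho_1=\min\big\{1,\ \min_{j\ge2}(A_1/A_j)^{1/(j-1)}\big\}.
\]
Regular scales below $\rho_1$ have order $1$, so $\rho_1\la N^{n_1}\rho_*$. By the Cauchy--Schwarz inequality and Plancherel's theorem,
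\begin{equation}\label{L2}
\sum_I\|F_I\|_2^2\lesssim\rho_*\int_0^1\|f_s\|_2^2\,ds\la N^{n_1}\rho_*^2\|f\|_1 .
\end{equation}

\subsection{A weighted decoupling inequality}
Put $b=d-1$. Divide the moment curve in $\R^j$ into $N$ arcs of equal parameter length, and let $g_1,\dots,g_N$ have Fourier supports in the $O(N^{-j})$-neighborhoods of these arcs. The theorem of Bourgain, Demeter and Guth \cite{BDG}, which is elementary for $j=1$, states that
\begin{equation}\label{BDG}
\Big\|\sum_lg_l\Big\|_{2b}^2\le\mathcal D_j^{1/b}\sum_l\|g_l\|_{2b}^2,\qquad
\mathcal D_j\lesssim N^{\epsilon+\max\{0,\,b-j(j+1)/2\}} .
\end{equation}

Let $J$ be an $N$-adic interval whose length $\rho$ is regular of order $j$. Set
\[
\mathbf v_i=\rho^i\Lambda(\rho)^{-1}\,\partial_s^i(c(s),1)\big|_{s=s_J}\in\R^{d+1},\qquad0\le i<j .
\]
By \eqref{supp} and \eqref{taylor}, the frequencies of $F_J$ satisfy
\[
\mathbf v_i\cdot(\xi,\tau)=\frac{z_j}{A_j}\frac{u^{j-i}}{(j-i)!}+O(N^{-d}),\qquad|z_j|\sim A_j .
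\]
Fix a nonzero even Schwartz function $\zeta$ on $\R^j$ with compact Fourier support. For any $z\in\R^{d+1}$ we may apply \eqref{BDG} to the functions $y\mapsto\zeta(N^{-j}y)F_{J'}(z-\sum y_i\mathbf v_i)$, where $J'$ runs over the children of $J$. We obtain the pointwise bound
\begin{equation}\label{local}
(|F_J|^{2b}*\eta_J)^{1/b}\le\mathcal D_j^{1/b}\sum_{J'}(|F_{J'}|^{2b}*\eta_J)^{1/b}.
\end{equation}
Here $\eta_J$ is the image of $|\zeta(y)|^{2b}dy$ under $y\mapsto N^j\sum y_i\mathbf v_i$, normalized to have mass $1$. At an irregular scale, \eqref{local} holds with $\eta_J$ the Dirac mass and $N^b$ in place of $\mathcal D_j$.

Let $H_J$ be the convolution of the measures $\eta_{\tilde J}$ over the strict ancestors $\tilde J$ of $J$. For $W\ge0$, put
\[
\mathcal I_J=\int(|F_J|^{2b}*H_J)^{1/b}(W*H_J)^{1-1/b}.
\]
By H\"older's inequality, replacing $H_J$ by $H_J*\eta_J$ in both factors does not decrease $\mathcal I_J$. By Minkowski's inequality, \eqref{local} remains true with $H_J*\eta_J$ in place of $\eta_J$. Thus $\mathcal I_J\le\mathcal D_j^{1/b}\sum_{J'}\mathcal I_{J'}$, with the same modification at irregular scales. Iterating,
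\begin{equation}\label{iter}
\int|F|^2W^{1-1/b}\la\mathcal D^{1/b}\sum_I\mathcal I_I,\qquad\mathcal D=\prod_j\mathcal D_j^{n_j}.
\end{equation}

To estimate $\mathcal I_I$, let $\|z\|_I$ be the supremum of $|z\cdot(\xi,\tau)|$ over all $(\xi,\tau)$ for which there is an $s\in I$ with $|\phi^{(j)}(s)|\le A_j$ for $0\le j\le d$. Let $\tilde\eta_I$ be the probability density proportional to $(1+\|z\|_I)^{-d-2}$, and put $G_I=|F_I|^2*\tilde\eta_I$. The Fourier support of $F_I$ lies in a bounded dilate of the dual unit ball. Hence
\[
|F_I(z-z')|^2\lesssim(1+\|z'\|_I)^{d+2}G_I(z).
\]
By \eqref{taylor}, the vectors $\mathbf v_i$ of each regular ancestor of $I$ satisfy $\|\mathbf v_i\|_I\lesssim1$. So $\int(1+\|z'\|_I)^{b(d+2)}dH_I(z')\la1$, and therefore $(|F_I|^{2b}*H_I)^{1/b}\la G_I$.

Finally, let $\eta_0$ be the probability density proportional to $(1+N\Lambda(1)|z|)^{-d-2}$. Then $|F|^2\lesssim|F|^2*\eta_0$. For a set $Y$, take $W=(1_Y\nu)*\eta_0$. The growth condition on $\nu$ gives $W\la\Lambda(1)$. By \eqref{iter} and H\"older's inequality,
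\begin{equation}\label{refined}
\Big(\int_Y|F|^2d\nu\Big)^b\la\Lambda(1)\,\mathcal D\,\Big(\sum_I\|F_I\|_2^2\Big)\Big(\int_Y\sum_IG_I*H_I*\eta_0\,d\nu\Big)^{b-1}.
\end{equation}

\subsection{Proof of Proposition \ref{prop:C}}
The last integrand in \eqref{refined} is controlled by another operator of the class $\cT_m$. Indeed, \eqref{pos} gives
\[
|F_I(x,t)|^2\lesssim\rho_*\int_If*m_s'(x-tc(s))\,ds .
\]
Convolving a function $g(x-tc(s))$ with a probability measure on $\R^{d+1}$ amounts to convolving $g$ with a probability measure on $\R^d$. Hence there is a family $\tilde m$ with
\[
\sum_IG_I*H_I*\eta_0\lesssim\rho_*\cT_{\tilde m}f .
\]

Apply \eqref{refined} to $Y=\{|F|>\alpha/\mathcal K,\ \cT_{\tilde m}f\le2\mathcal K\alpha\}$, which has finite $\nu$-measure. Using \eqref{L2} and $b+1=d$, we get
\[
\alpha^d\nu(Y)\la\Lambda(1)\,\mathcal D\,N^{n_1}\rho_*^d\,\|f\|_1 .
\]
We evaluate the right side by \eqref{count} and \eqref{BDG}. The factors $N^\epsilon$ have product $\la1$. Apart from these, a scale of order $1$ contributes $N^{1+(d-2)+1-d}=1$. A scale of order $2\le j\le d$ contributes
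\[
N^{j+\max\{0,\,d-1-j(j+1)/2\}-d}\le1 .
\]
Thus $\alpha^d\nu(Y)\la\|f\|_1$.

On $\R^d\times[1,2]$, the set $\{\cT_mf>\alpha\}$ is covered by the $\mathcal K$ sets $Y$ together with the $\mathcal K$ sets $\{\cT_{\tilde m}f>2\mathcal K\alpha\}$. We estimate the latter by the definition of $\mathfrak C$, and conclude that
\[
\mathfrak C\le O(\delta^{-C\epsilon})+\mathcal K(2\mathcal K)^{-d}\,\mathfrak C .
\]
Since $\mathfrak C$ is finite, the last term can be absorbed. \qed

\begin{thebibliography}{99}

\bibitem{BGZZ} S. Basu, S. Guo, R. Zhang and P. Zorin-Kranich, \emph{A stationary set method for estimating oscillatory integrals}, J. Eur. Math. Soc. 28 (2026), 2067--2100.

\bibitem{BGHS} D. Beltran, S. Guo, J. Hickman and A. Seeger, \emph{Sharp $L^p$ bounds for the helical maximal function}, Amer. J. Math. 147 (2025).

\bibitem{B} J. Bourgain, \emph{Averages in the plane over convex curves and maximal operators}, J. Analyse Math. 47 (1986).

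\bibitem{BDG} J. Bourgain, C. Demeter and L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. 184 (2016).

\bibitem{BLMW} S. Buschenhenke, W. Li, D. M\"uller and H. Wang, \emph{$L^p$-estimates for maximal averages along mixed homogeneous hypersurfaces in $\R^3$}, arXiv:2608.22012.

\bibitem{CIW} A. Carbery, M. Iliopoulou and H. Wang, \emph{Some sharp inequalities of Mizohata--Takeuchi-type}, Rev. Mat. Iberoam. 40 (2024).

\bibitem{GMO} S. Gan, D. Maldague and C. Oh, \emph{Sharp local smoothing estimates for curve averages}, preprint, 2025.

\bibitem{GOS} S. Gan, C. Oh and J. Shin, \emph{Sharp helical maximal estimates in all dimensions}, arXiv:2610.37250.

\bibitem{Gb} M. Greenblatt, \emph{Maximal averages over hypersurfaces and the Newton polyhedron}, arXiv:1002.0109.

\bibitem{G} A. Greenleaf, \emph{Principal curvature and harmonic analysis}, Indiana Univ. Math. J. 30 (1981).

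\bibitem{Gr} M. Gromov, \emph{Entropy, homology and semialgebraic geometry}, Ast\'erisque 145--146 (1987).

\bibitem{GIOW} L. Guth, A. Iosevich, Y. Ou and H. Wang, \emph{On Falconer's distance set problem in the plane}, Invent. Math. 219 (2020).

\bibitem{IKM} I. A. Ikromov, M. Kempe and D. M\"uller, \emph{Estimates for maximal functions associated with hypersurfaces in $\R^3$ and related problems of harmonic analysis}, Acta Math. 204 (2010), 151--271.

\bibitem{IT} I. A. Ikromov and G. Toshpulatov, \emph{Sharp estimates for the Fourier transform of surface-carried measures and maximal operators associated with hypersurfaces in $\R^4$ with vanishing Gaussian curvature}, arXiv:2602.18163.

\bibitem{IU} I. A. Ikromov and S. E. Usmanov, \emph{On boundedness of maximal operators associated with hypersurfaces}, J. Math. Sci. 264 (2022).

\bibitem{I} A. Iosevich, \emph{Maximal operators associated to families of flat curves in the plane}, Duke Math. J. 76 (1994).

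\bibitem{IS1} A. Iosevich and E. Sawyer, \emph{Oscillatory integrals and maximal averages over homogeneous surfaces}, Duke Math. J. 82 (1996).

\bibitem{IS2} A. Iosevich and E. Sawyer, \emph{Maximal averages over surfaces}, Adv. Math. 132 (1997).

\bibitem{KLO} H. Ko, S. Lee and S. Oh, \emph{Maximal estimates for averages over space curves}, Invent. Math. 228 (2022).

\bibitem{M} R. Manna, \emph{Maximal averages associated to families of finite type surfaces}, arXiv:1510.08649.

\bibitem{Oh} S. Oh, \emph{Maximal estimates for averages over degenerate hypersurfaces}, arXiv preprint, January 2025.

\bibitem{PW} J. Pila and A. J. Wilkie, \emph{The rational points of a definable set}, Duke Math. J. 133 (2006).

\bibitem{R} J. L. Rubio de Francia, \emph{Maximal functions and Fourier transforms}, Duke Math. J. 53 (1986).

\bibitem{SS} C. D. Sogge and E. M. Stein, \emph{Averages of functions over hypersurfaces in $\R^n$}, Invent. Math. 82 (1985).

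\bibitem{S} E. M. Stein, \emph{Maximal functions: spherical means}, Proc. Nat. Acad. Sci. U.S.A. 73 (1976).

\bibitem{Y} Y. Yomdin, \emph{Volume growth and entropy}, Israel J. Math. 57 (1987).

\end{thebibliography}

\end{document}
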